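\documentclass{amsart}
\usepackage{amssymb}
\newtheorem*{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\fr}{fr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Random matrix statistics for a single waveguide]
{Random matrix statistics for the phase shifts and eigenvalues of a single waveguide}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a Schr\"odinger operator on a strip, with a slowly growing confining potential and a row of smooth bumps of independent random heights. For almost every choice of the heights, the phase shifts have the local statistics of the circular orthogonal ensemble along a set of energies of density one. When the strip is closed by a wall, the sequence of eigenvalues has the local statistics of the Gaussian orthogonal ensemble. The operator is fixed and only the energy tends to infinity.
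\end{abstract}

\maketitle

\section{Introduction and statement of the result}

According to Berry and Tabor \cite{BT}, the high eigenvalues of a typical integrable system are locally distributed like a Poisson process. According to Bohigas, Giannoni and Schmit \cite{BGS}, those of a chaotic system are distributed like the eigenvalues of a large random matrix. Smilansky and his collaborators proposed the same alternative for the phase shifts of a scattering system. Its second half \cite{BS} predicts the statistics of the circular orthogonal ensemble (COE). Zelditch and Zworski \cite{ZZ} proved a version of the first half, for the pair correlation on surfaces of revolution with a cylindrical end. In their theorem the operator is chosen once, outside a null set, and then the energy tends to infinity. Here we prove the random matrix law in that form for a class of waveguides, both for the phase shifts and for the eigenvalues of the associated closed system.

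The earlier proofs of random matrix statistics known to us concern sequences of operators. The closest are those of Valk\'o--Vir\'ag \cite{VV} and Sadel--Vir\'ag \cite{SV}. They obtain the statistics of the Gaussian orthogonal ensemble (GOE) for discrete Schr\"odinger operators on certain sequences of long boxes, with disorder tending to zero. Transfer matrices of wires with a fixed number of channels and vanishing disorder are studied in \cite{BD}, \cite{SSB}, and band matrices of growing width in \cite{YY}. Smoothed spectral statistics are treated in \cite{Ru} for random surfaces of large genus, and in \cite{Mo} for random perturbations of Anosov systems. Apart from operators built out of a prescribed spectrum, we know of no earlier fixed Schr\"odinger operator whose high energy spacings are proved to obey a random matrix law.

We now describe the model. On $\RR_r\times(0,\pi)_y$, with Dirichlet conditions, let
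\begin{equation}\label{eq:H}
H=-\partial_r^2-\partial_y^2+W(r)+V(r,y),\qquad V(r,y)=\sum_{j\ge0}\xi_j\,v(r-j,y).
\end{equation}
Here $W$ is smooth and nondecreasing, $W=0$ for $r\le1$, and $W=r^\alpha$ for $r\ge2$. The $\xi_j\in[-1,1]$ are independent and identically distributed. Their law dominates a positive multiple of Lebesgue measure on some interval $[0,\xi_*]$, $\xi_*>0$. The bump $v\in C_c^\infty((0,1)\times(0,\pi))$ is real, and we assume that
\begin{equation}\label{eq:v}
\text{all real zeros of }\ \hat v(\nu)=\iint v(r,y)\,e^{i\nu r}\cos y\,dr\,dy\ \text{ are simple.}
\end{equation}
This excludes the mirror symmetry $y\mapsto\pi-y$. It holds, for instance, for $v_1(r)v_2(y)$ if $\int v_2\cos y\,dy\ne0$ and $v_1$ is an infinite convolution of normalized indicators of intervals with pairwise incommensurable lengths. The size of $v$ is arbitrary.

The end $r<0$ is cylindrical. At energy $E$ it carries $N=[\sqrt E]$ propagating modes, and the scattering matrix $\mathbf S(E)$ is a symmetric unitary $N\times N$ matrix (see Sect.~3). We write its eigenvalues as $e^{2\pi i\delta_k(E)}$ and put
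\[ \mathcal X_E=\{N(\delta_k(E)+m):\ 1\le k\le N,\ m\in\ZZ\}. \]
When $V=0$ the variables separate and $\mathbf S(E)$ is diagonal, as in \cite{ZZ}.

Let $H_+$ be the operator \eqref{eq:H} on $r>0$ with a Dirichlet condition at $r=0$. It has discrete spectrum $E_1\le E_2\le\dots$, which we scale to unit mean spacing:
\[ \mathcal X=\{x_j\},\qquad x_j=x(E_j),\qquad x(E)=\frac{E_+^{1+1/\alpha}}{4+4/\alpha}. \]

A {\em pattern} is a choice of numbers $0<s_1<\dots<s_p$ and integers $k_1,\dots,k_p\ge0$. It {\em occurs at $x$} in a discrete set if $(x,x+s_i]$ contains exactly $k_i$ points of the set for each $i$, counted with multiplicity. We denote by $P$ the probability that it occurs at $0$ in the process $\mathrm{Sine}_1$ of intensity one. This process is the common local limit of the COE and the GOE \cite{Me}.

\begin{thm}
There is an absolute constant $\alpha_0>0$ such that, for $0<\alpha\le\alpha_0$ and almost every sequence $(\xi_j)$, the following holds.

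{\rm (a)} For every pattern,
\[ \lim_{X\to\infty}\frac1X\,\bigl|\{x\in[0,X]:\text{ the pattern occurs at $x$ in }\mathcal X\}\bigr|=P . \]

{\rm (b)} There is a set of energies of density one along which, for every pattern,
\[ \lim_{E\to\infty}\frac1N\,\bigl|\{x\in[0,N]:\text{ the pattern occurs at $x$ in }\mathcal X_E\}\bigr|=P . \]

In particular the spacings $x_{j+1}-x_j$ have the Gaudin--Mehta distribution of the GOE. Along the set in {\rm (b)}, so do the scaled spacings between phase shifts.
\end{thm}

The theorem does not settle the conjecture of \cite{BGS} for a compact manifold. It relies on the disorder and on the great length $E^{1/\alpha}$ of the classically allowed region, and the proof gives a very small $\alpha_0$. Heuristically, a classical particle forgets its transverse energy after the much shorter distance $E^2$. We neither prove nor use any ergodicity.

The proof has three parts. First, smooth bumps do not reflect fast waves. Hence a long initial part of the guide acts by a product $G$ of independent unitary matrices, and the rest acts by a matrix whose time delay is spread over many channels (Sects.~2 and 3). Second, if $G$ contained a Haar distributed factor on most of the channels, these facts alone would force $\mathrm{Sine}_1$ statistics (Sect.~4). Third, a convexity argument allows us to insert such a factor (Sect.~5). This is a weak form of the isotropy hypothesis of Mello--Pereyra--Kumar \cite{MPK}.

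\section{Waveguides with a cylindrical end}

Throughout, $T$ is large and
\[ \lambda=T^{1/2},\quad L=T^{1/\alpha},\quad r_1=\lceil\lambda^c\rceil,\quad R=2r_1,\quad \alpha_0=1/(10c), \]
where $c\ge100$ is an absolute constant chosen in Sect.~5. Thus $W(R+1)\le2\lambda^{1/10}$ and $L\ge\lambda^{20c}$. This section and the next are deterministic, and their estimates are uniform in $(\xi_j)$.

We expand $w=\sum w_k(r)\varphi_k(y)$, where $\varphi_k=(2/\pi)^{1/2}\sin ky$. With inner products in $L^2(0,\pi)$, put $[w,u]=(\langle w',u\rangle-\langle w,u'\rangle)/2i$. Then
\begin{equation}\label{eq:green}
2i\,\partial_r[w,u]=\langle w,(H-E)u\rangle-\langle(H-E)w,u\rangle .
\end{equation}
Fix $E\in[T,3T]$ and let $\kappa_k(r)^2=E-W(r)-k^2$. The {\em cell} $j\ge0$ is the region $j\le r\le j+1$, and $\|\cdot\|_j$ is the $L^2$ norm on it. Let $n_j$ be the number of $k\ge1$ with $\kappa_k(j+1)^2\ge\lambda^{1/4}$. This number is nonincreasing in $j$. We call the cell {\em open} if $n_j\ge\lambda^{1/2}$.

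At an endpoint $j$ of an open cell we describe these modes by amplitudes $a_k(j)$, $b_k(j)$:
\begin{equation}\label{eq:amp}
w_k(j)=\frac{a_k+b_k}{\sqrt{\re p_k}},\qquad w_k'(j)=\frac{i(p_ka_k-\bar p_kb_k)}{\sqrt{\re p_k}} .
\end{equation}
The numbers $p_k=p_k(j)=\kappa_k(j)+O(1)$ are constructed below. They do not depend on $\xi$, and $p_k(0)=\kappa_k(0)$. The contribution of these modes to $[w,\tilde w]$ is $\langle a,\tilde a\rangle-\langle b,\tilde b\rangle$.

\begin{prop}\label{p:cell}
For each open cell there is a unitary $n_j\times n_j$ matrix $g_j(\xi_j)$, diagonal for $\xi_j=0$, with the following property. If $|E'-E|\le1$ and $(H-E')w=0$ in the cell, then the amplitudes with $k\le n_j$ satisfy
\begin{gather}
\|w\|_j^2\ge(1-C\lambda^{-1/8})\sum_{k\le n_j}\frac{|a_k|^2+|b_k|^2}{\kappa_k}\quad\text{at either endpoint},\label{eq:mass}\\
|a(j+1)-g_ja(j)|+|b(j+1)-\bar g_jb(j)|\le C(L^{-3}+|E'-E|)\|w\|_j .\label{eq:step}
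\end{gather}
\end{prop}

\begin{proof}
We construct approximate right-moving solutions by an iteration of the kind used in adiabatic theory \cite{Ne}. Let $n=n_j$, let $\iota$ be the inclusion of the first $n$ modes, and let $\Pi$ be the projection onto the others. Put $\Lambda=\diag(\kappa_k)_{k\le n}$ and $\Gamma=\diag(\kappa_k^2)_{k>n}$. The function
\[ u=(\iota+\Psi(r))f(r),\qquad f'=i(\Lambda+Z(r))f,\qquad \Psi=\Pi\Psi, \]
solves $(H-E)u=0$ if
\begin{equation}\label{eq:ric}
\begin{aligned}
\Lambda Z+Z\Lambda&=i\Lambda'+iZ'-Z^2-\iota^*V(\iota+\Psi),\\
\Psi\Lambda^2-\Gamma\Psi&=\Psi''+2i\Psi'(\Lambda+Z)+(\Psi\iota^*-\Pi)V(\iota+\Psi).
\end{aligned}
\end{equation}
The left sides are inverted by
\[ Y\mapsto\int_0^\infty e^{-t\Lambda}Ye^{-t\Lambda}\,dt,\qquad Y\mapsto\int_0^\infty e^{t\Gamma}Ye^{-t\Lambda^2}\,dt . \]
The first map has norm at most $\lambda^{-1/8}$. The second does not depend on $r$. Since $\kappa_n^2-\kappa_{n+1}^2=2n+1\ge\kappa_{n+1}^2$, we have
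\[ \|e^{t\Gamma}\|\,\|e^{-t\Lambda^2}\|\le e^{-2nt},\qquad \|e^{t\Gamma}\|\,\|\Lambda e^{-t\Lambda^2}\|\le Ct^{-1/2}e^{-nt}. \]
So the second map gains a factor $Cn^{-1/2}$, even on the term $\Psi'\Lambda$.

Let $\mathcal T$ be the map that inserts $(Z,\Psi)$ on the right of \eqref{eq:ric} and solves for the left. All derivatives of $\Lambda$ of positive order are bounded. Hence $\|\mathcal T0\|_{C^m}\le C_m\lambda^{-1/8}$, and on bounded sets $\mathcal T$ is Lipschitz from $C^{m+2}$ to $C^m$ with constant $C_m\lambda^{-1/8}$. After a number of iterations depending only on $\alpha$, starting from $0$, we obtain $Z,\Psi=O(\lambda^{-1/8})$ that solve \eqref{eq:ric} up to $O(L^{-4})$.

The iteration is local in $r$. Near the ends of the cell $V=0$, so there $\Psi=0$ and $Z=\diag(z_k)$, where $z_k(r)$ depends only on $k$, $E$ and $W$. We put $p_k=\kappa_k+z_k$.

For $d\in\CC^n$ let $u_d$ be the resulting function with amplitudes $(a,b)=(d,0)$ at $j$. At $j+1$ it has amplitudes $(\tilde gd,0)$ for a matrix $\tilde g$. At both ends it has no modes $k>n$. Moreover $\|u_d\|_j\le C|d|$ and $\|(H-E)u_d\|_j\le CL^{-4}|d|$. By \eqref{eq:green}, $\tilde g^*\tilde g=1+O(L^{-4})$. We let $g_j$ be the unitary factor in the polar decomposition of $\tilde g$.

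To prove \eqref{eq:mass}, freeze $\kappa_k$ at the endpoint. The vector $(w_k''+\kappa_k^2w_k)_{k\le n}$ has $L^2$ norm $O(\|w\|_j)$. By Duhamel's formula, $(w_k)_{k\le n}$ is within $O(\lambda^{-1/8}\|w\|_j)$ of the free solution with the same Cauchy data. The $k$th component of that solution has squared norm $(1+O(\kappa_k^{-1}))(|a_k|^2+|b_k|^2)/\kappa_k$.

Finally, \eqref{eq:green} for $w$ and $u_d$ gives
\[ \tilde g^*a(j+1)=a(j)+O(L^{-4}+|E'-E|)\|w\|_j . \]
By \eqref{eq:mass} we may replace $\tilde g$ by $g_j$, which gives \eqref{eq:step} for $a$. For $b$ we apply this to $\bar w$.
\end{proof}

We call $E\in[T,2T]$ {\em regular} if $|E-k^2|\ge\lambda^{1/2}$ for all $k$. The other energies have measure $o(T)$. For regular $E$ we have $n_j=N$ when $j\le R$. We then define
\begin{equation}\label{eq:G}
G(E)=\gamma_{R-1}\cdots\gamma_0,\qquad \gamma_j=D_{j+1}^{-1}\,g_j(\xi_j)\,D_j,\qquad D_j=g_{j-1}(0)\cdots g_0(0).
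\end{equation}
Thus $G=D_R^{-1}g_{R-1}(\xi_{R-1})\cdots g_0(\xi_0)$, and $\gamma_j$ depends only on $\xi_j$.

\begin{lem}\label{l:born}
Let $E$ be regular, $\kappa_k=\kappa_k(r_1)$ and $D=\diag(e^{i\kappa_k})$. For $0\le j-r_1\le r_1^{1/8}$,
\[ \gamma_j=1+\xi_jD^{-j}XD^j+O(\xi_j^2+r_1^{-1/4}), \]
where $X^*=-X$, $\|X\|\le1$, and
\begin{equation}\label{eq:X}
|X_{kl}|=\frac1{2\sqrt{\kappa_k\kappa_l}}\Bigl|\iint v\,e^{i(\kappa_l-\kappa_k)r}\varphi_k\varphi_l\,dr\,dy\Bigr| .
\end{equation}
\end{lem}

\begin{proof}
Let $u_d^\xi$ be the function $u_d$ above for $\xi_j=\xi$. The operators $Z$ and $\Psi$ are polynomials in $\xi$ of bounded degree with bounded coefficients, so $u_d^\xi=u_d^0+O(|\xi||d|)$. By \eqref{eq:green}, for unit vectors $d,d'$,
\[ \langle g_j(\xi)d,g_j(0)d'\rangle-\langle d,d'\rangle=\frac\xi{2i}\iint v(r-j,y)\,u_d^0\,\overline{u_{d'}^0}+O(\xi^2+L^{-3}). \]
On these cells $W-W(r_1)$ and its derivatives are $O(r_1^{-3/8})$. Up to errors of that size, $u_d^0=\sum d_k\kappa_k^{-1/2}e^{i\kappa_k(r-j)}\varphi_k$ and $g_j(0)=D$. Hence $D_j=D^{j-r_1}D_{r_1}+O(r_1^{-1/4})$. Conjugation by the diagonal matrix $D^{-r_1}D_{r_1}$ changes only the phases of the entries. Finally $\|X\|\le C/\kappa_N\le1$.
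\end{proof}

We also need to know that the modes $k>N$ are small in front of the bumps.

\begin{lem}\label{l:ev}
Let $E$ be regular, $|E'-E|\le1$, and $\xi_j=0$ for $j<r_0$, where $r_0\ge0$ is an integer. Let $(H-E')w=0$, and suppose that each $w_k$ with $k>N$ vanishes at $0$ or decays as $r\to-\infty$. Then there is $c_0>0$, depending only on $v$, such that
\[ \sum_{k>N}|w_k(r)|^2+|w_k'(r)|^2=O(\lambda^{-\infty})\|w\|_{r_0}^2,\qquad 0\le r\le r_0+c_0 . \]
\end{lem}

\begin{proof}
Choose $c_0$ so that $v=0$ for $r\le4c_0$. For $r\le r_0+4c_0$ we have $w_k''=(k^2+W-E')w_k$, with coefficient at least $\lambda^{1/2}/4$. So $|w_k|$ is convex and has logarithmic derivative at least $\lambda^{1/4}/2$. Therefore
\[ |w_k(r)|+c_0|w_k'(r)|\le|w_k(r_0+2c_0)|\le e^{-c_0\lambda^{1/4}/2}|w_k(r')| \]
for all $r'\in[r_0+3c_0,r_0+4c_0]$. We square, integrate in $r'$ and sum over $k$.
\end{proof}

\section{Scattering theory and time delay}

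We recall the definition of $\mathbf S(E)$; see \cite{Ch} for scattering with cylindrical ends. For $E$ outside a countable set and $a\in\CC^N$, there is a unique solution of $(H-E)w=0$ that is square integrable on $r>0$, is bounded on $r<0$, and has $a(0)=a$. Its modes $k>N$ decay as $r\to-\infty$. We put $\mathbf S(E)a=b(0)$. From now on $\|w\|$ is the $L^2$ norm on $r>0$.

Dirichlet--Neumann bracketing over the cells gives Weyl's law:
\begin{equation}\label{eq:weyl}
\#\{j:E_j\le E\}=x(E)+O(E^{1/2+1/\alpha}),\qquad \rho(E)\stackrel{\rm def}{=}x'(E)=\tfrac14E^{1/\alpha}.
\end{equation}

As in Doron--Smilansky \cite{DS}, we detect the eigenvalues of $H_+$ with a scattering matrix. The following variant makes the relation exact. Fix a regular $E$, and with it $N$ and the amplitudes \eqref{eq:amp} at $r=0$. Consider the solutions of
\begin{equation}\label{eq:aux}
(H-E')w=0\ \text{ in }r>0,\qquad w\in L^2,\qquad w_k(0)=0\ \text{ for }k>N .
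\end{equation}
Adding the conditions $w_k'(0)=0$, $k\le N$, gives a self-adjoint problem with compact resolvent. So the Neumann-to-Dirichlet matrix of \eqref{eq:aux} is meromorphic in $E'$, and real symmetric for real $E'$. Taking its Cayley transform, we see that $b(0)=S(E',E)a(0)$, where $S(E',E)$ is symmetric, unitary and real analytic in $E'$. Green's formula at two nearby energies gives the Wigner--Smith identity
\begin{equation}\label{eq:ws}
\langle-iS^*\partial_{E'}S\,a,a\rangle=\tfrac12\|w\|^2,\qquad a=a(0).
\end{equation}
In particular $w$ has no real poles as a function of $E'$. Each nonzero vector in $\ker(1+S(E',E))$ gives an eigenfunction of $H_+$.

A real analytic family $U(t)$, $0\le t\le\tau$, of unitary $N\times N$ matrices will be called a {\em path} if $Q=Q_U=-iU^*U'$ is positive definite. Write its eigenvalues as $-e^{2\pi i\theta_j(t)}$ with $\theta_j$ analytic. The $\theta_j$ increase. The {\em crossings} of $U$ are the times at which $-1$ is an eigenvalue, counted with multiplicity. The number of crossings in $(t,t']$ is
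\begin{equation}\label{eq:cross}
\frac1{2\pi}\int_t^{t'}\tr Q+\sigma(U(t))-\sigma(U(t')),\qquad \sigma(U)=\sum_j\{\theta_j\}\in[0,N).
\end{equation}
To measure how far $Q$ is spread out, we put
\[ \mu_M(Q)=\frac1{2\pi}\min_{\operatorname{codim}\mathcal L\le4M}\tr\min(Q|_{\mathcal L},N^{-1/10}), \]
where $Q|_{\mathcal L}$ is the compression of $Q$ to the subspace $\mathcal L\subset\CC^N$.

Let $\tau=\lambda^2$. A superscript $0$ will mean that $\xi_j$ is replaced by $0$ for $j<R$. We attach two symmetric paths to each regular $E$. In the {\em closed case}, used for part (a) of the Theorem, they are
\[ S_E(t)=S(E+t/\rho(E),E),\qquad S_E^0(t)=S^0(E+t/\rho(E),E). \]
In the {\em open case}, used for part (b), they are
\[ S_E(t)=e^{2\pi it/N}\mathbf S(E),\qquad S_E^0(t)=e^{2\pi it/N}S^0(E,E). \]
Means are taken over regular $E\in[T,2T]$ and $t\in[0,\tau]$. We say that a statement holds {\em mostly} if it fails on a set of $(E,t)$ of relative measure $o(1)$ as $T\to\infty$.

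\begin{prop}\label{p:det}
In both cases, uniformly in $(\xi_j)$:
\begin{enumerate}
\item[(i)] the mean of $|\tr Q/2\pi-1|$ tends to $0$, for $S_E$ and for $S_E^0$;
\item[(ii)] for every $\delta>0$ and all small enough $\epsilon>0$, mostly $\mu_{3\epsilon\lambda}(Q_{S_E^0})\ge1-\delta$;
\item[(iii)] mostly $\|S_E(t)-G(E)^{\mathsf T}S_E^0(t)G(E)\|\le\lambda^{-20}$;
\item[(iv)] mostly $\|(1+S_E(t))^{-1}\|\le\lambda^{10}$.
\end{enumerate}
In the closed case the crossings of $S_E$ account for all eigenvalues of $H_+$ in $(E,E+\tau/\rho(E)]$, except for a number with mean $o(\tau)$.
\end{prop}

\begin{proof}
In the open case $Q=(2\pi/N)\,\mathrm{Id}$, and (i), (ii), (iv) are immediate.

{\em Proof of} (i) {\em and} (ii) {\em in the closed case.} Since $(\xi_j)$ is arbitrary, it suffices to treat $S_E$. By \eqref{eq:weyl}, the mean number of eigenvalues in $(E,E+\tau/\rho(E)]$ is at most $(1+o(1))\tau$. As $N=o(\tau)$, formula \eqref{eq:cross} shows that
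\begin{equation}\label{eq:upper}
\text{the mean of }\tr Q/2\pi\text{ is at most }1+o(1).
\end{equation}
So mostly $\tr Q\le\lambda$. Fix such a pair $(E,t)$ and let $E'=E+t/\rho(E)$. By \eqref{eq:ws}, the solution of \eqref{eq:aux} with $a(0)=a$, $|a|=1$, satisfies
\begin{equation}\label{eq:apriori}
\|w\|^2\le C\lambda L .
\end{equation}

We apply Proposition \ref{p:cell} at the energy $E'$ to the successive open cells, discarding coordinates whenever $n_j$ drops. Passing from $E$ to $E'$ changes the amplitudes at $0$ by $O(\lambda^2/L)$. We obtain
\[ a(j)=P_ja+O(\lambda^2/L),\qquad b(j)=\bar P_jSa+O(\lambda^2/L). \]
Here $P_j:\CC^N\to\CC^{n_j}$ is a product of unitary matrices and coordinate projections, so $P_jP_j^*=1$. With $\Lambda_j=\diag(\kappa_k(j))_{k\le n_j}$, \eqref{eq:mass} and \eqref{eq:ws} give $Q\ge(1-o(1))Q_1-O(\lambda^2/L)$, where
\[ Q_1=\frac1{2\rho(E)}\sum_{j\text{ open}}\bigl(P_j^*\Lambda_j^{-1}P_j+(\bar P_jS)^*\Lambda_j^{-1}\bar P_jS\bigr). \]
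Clearly $\|Q_1\|\le C\lambda^{-1/8}\le N^{-1/10}$. Each of the two matrices in the $j$th term has nonzero eigenvalues $1/\kappa_k(j)$, $k\le n_j$. Compressing to codimension at most $4M$ lowers its trace by at most the sum of the $4M$ largest of them. For $M=3\epsilon\lambda$ we therefore have
\begin{align*}
\mu_M(Q)&\ge\frac{1-o(1)}{2\pi\rho(E)}\sum_{j\text{ open}}\ \sum_{k\le n_j-4M}(E'-W(j)-k^2)^{-1/2}-o(1)\\
&\ge\frac2\pi\int_0^1\arcsin\Bigl(1-\frac{12\epsilon}{\sqrt{1-s^\alpha}}\Bigr)_+ds-o(1).
\end{align*}
In the last step we compared the inner sum with an integral and put $j=sE^{1/\alpha}$. The main term tends to $1$ as $\epsilon\to0$, which proves (ii).

Taking $\epsilon=0$ shows that mostly $\tr Q/2\pi\ge1-o(1)$. With \eqref{eq:upper} this proves (i). By (i) and \eqref{eq:cross}, the mean number of crossings is $(1+o(1))\tau$, which proves the last assertion of the proposition.

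{\em Proof of} (iii). Let $w$ and $w^0$ be the solutions that define $S_E$ and $S_E^0$, with incoming amplitudes $a$ and $a^0$ of length one. In the closed case both mostly satisfy \eqref{eq:apriori}, and $|E'-E|\le C\lambda^2/L$.

In the open case $E'=E$, and we claim that mostly $\|w\|,\|w^0\|\le C\lambda^2L$. Let $\chi(r)$ vanish near $0$ and equal $1$ for $r\ge c_0$. By Lemma \ref{l:ev} with $r_0=0$,
\[ \|(1-\chi)w\|+\|(H_+-E)\chi w\|\le C\lambda+O(\lambda^{-\infty})\|w\| . \]
By \eqref{eq:weyl}, mostly $\dist(E,\operatorname{spec}H_+)\ge1/(\lambda L)$. This gives the claim for $w$, and $w^0$ is treated in the same way.

In both cases, summing \eqref{eq:step} over $j<R$ gives, up to errors $O(\lambda^{-21})$,
\[ a(R)=D_RGa,\quad b(R)=\overline{D_RG}\,b(0),\quad a^0(R)=D_Ra^0,\quad b^0(R)=\bar D_Rb^0(0). \]
For $r\ge R$ the functions $w$ and $w^0$ are $L^2$ solutions of the same equation, so $[w,w^0](R)=0$. The modes $k>N$ contribute $O(\lambda^{-\infty})$ to this quantity. Indeed, Lemma \ref{l:ev} applies to $w^0$ with $r_0=R$, and elliptic regularity bounds the Cauchy data of $w$ by $C\lambda^2\|w\|$. Hence
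\[ \langle Ga,a^0\rangle=\langle\bar Gb(0),b^0(0)\rangle+O(\lambda^{-21}). \]
This says that $G=(S_E^0)^*\bar GS_E+O(\lambda^{-21})$, which gives (iii).

{\em Proof of} (iv) {\em in the closed case.} For $d\in\CC^N$ let $w$ be the $L^2$ solution of $(H-z)w=0$ with $w(0)=d$. Put $\mathcal M(z)d=(w_k'(0))_{k\le N}$. The entries of $\mathcal M$ do not depend on $N$, and $\im\langle\mathcal Md,d\rangle=\im z\,\|w\|^2$.

Let $\im z=1$ and $|z|\le3T$. Extending $d$ by a cutoff and applying the resolvent of $H_+$ gives $\|w\|\le C\lambda^2|d|$. The free equation near $r=0$ then gives $\|\mathcal M(z)\|\le C\lambda^4$.

We use Kolmogorov's inequality: a holomorphic function $m$ with $\im m\ge0$ in the upper half plane satisfies
\[ \int_{|x-x_0|\le1}|m(x)|^{1/2}dx\le C|m(x_0+i)|^{1/2}. \]
(The function $\re(e^{-i\pi/4}m^{1/2})$ is harmonic and comparable to $|m|^{1/2}$.) By polarization, each entry of $\mathcal M(E')$ exceeds $\lambda^9$ on a set of relative measure $O(\lambda^{-5/2})$. So mostly $\|\mathcal M(E')\|\le2\lambda^{10}$. By \eqref{eq:amp},
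\[ 2(1+S)^{-1}=1-i\Lambda_0^{-1/2}\mathcal M\Lambda_0^{-1/2}, \]
with $\Lambda_0$ taken at the energy $E$. This gives (iv).
\end{proof}

\section{Circular ensembles}

Fix a pattern. For a path $U$, let $\fr(U)$ be $1/\tau$ times the measure of the set of $t\in[0,\tau-s_p]$ at which the pattern occurs in the crossings of $U$. This frequency is stable in the following sense.

\begin{lem}\label{l:stab}
Let $U,\tilde U$ be paths of size $N\le2\lambda$ with $\int_0^\tau|\tr Q_U-\tr Q_{\tilde U}|\le\eta\tau$. Suppose that $\|(1+U)^{-1}\|\le\lambda^{10}$ and $\|U-\tilde U\|\le3\lambda^{-20}$ outside a set of measure $\eta\tau$. Then $|\fr(U)-\fr(\tilde U)|\le C_0\eta$, where $C_0$ depends only on the pattern.
\end{lem}

\begin{proof}
Outside the exceptional set, no matrix on the shortest geodesic from $U(t)$ to $\tilde U(t)$ has the eigenvalue $-1$. So there $\sigma(U)-\sigma(\tilde U)=O(\lambda^{-19})$. Also $\int_t^{t+s_p}|\tr Q_U-\tr Q_{\tilde U}|\le1$ outside a set of measure $s_p\eta\tau$. By \eqref{eq:cross}, for $t$ outside a set of measure $C_0\eta\tau$, the numbers of crossings of $U$ and $\tilde U$ in each $(t,t+s_i]$ differ by less than one. They are therefore equal.
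\end{proof}

The COE of size $n$ is the law of $uu^{\mathsf T}$ with $u$ Haar distributed in $U(n)$. We use two classical facts \cite{Me}. Its eigenphases, scaled to unit density, converge in law to $\mathrm{Sine}_1$. The process $\mathrm{Sine}_1$ is stationary, symmetric under reflection, and ergodic, since its cluster functions tend to zero at infinity.

The next proposition says that one Haar factor determines the statistics of the crossings. For quantum graphs with nearly equal bond lengths, the relation between crossings and eigenphases was studied in \cite{BW}.

\begin{prop}\label{p:univ}
For every $\eta>0$ there is $\delta>0$ with the following property. Let $N\ge\delta^{-10}$, $\tau\ge N/\delta$, and let $\mathcal H\subset\CC^N$ have codimension at most $M\le N/4$. Let $B$ be a symmetric path such that
\[ \frac1{2\pi\tau}\int_0^\tau\tr Q_B\le1+\delta,\qquad \mu_M(Q_B(t))\ge1-\delta\ \text{ outside a set of measure }\delta\tau . \]
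Let $h$ be Haar distributed in $SU(\mathcal H)$ and act trivially on $\mathcal H^\perp$. Then for all $g,g'\in U(N)$,
\[ \PP\bigl(|\fr((ghg')^{\mathsf T}B\,(ghg'))-P|>\eta\bigr)\le\eta . \]
\end{prop}

\begin{proof}
{\em Step 1: extracting a circular ensemble.} The hypotheses are invariant under $B\mapsto g^{\mathsf T}Bg$, so we may take $g=1$. The crossings in question are then those of $hAh^{\mathsf T}B$, where $A=g'g'^{\mathsf T}$.

The map $\mathcal Jx=A\bar x$ is an antiunitary involution. It preserves $\mathcal F=\mathcal H\cap\mathcal J\mathcal H$, whose dimension is $n\ge N-2M$. Choose a unitary matrix $O$ whose columns are fixed by $\mathcal J$ and whose first $n$ columns span $\mathcal F$. Then $A=OO^{\mathsf T}$.

In law, $h=h_1O(u\oplus1)O^{-1}$, where $h_1\in SU(\mathcal H)$ and $u\in SU(n)$ are independent and Haar distributed. We condition on $h_1$ and replace $B$ by $(h_1O)^{\mathsf T}B\,h_1O$. It remains to study the crossings of
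\[ (\mathcal C\oplus1)B(t),\qquad \mathcal C=uu^{\mathsf T}. \]
The law of $\mathcal C$ is invariant under $\mathcal C\mapsto o^{\mathsf T}\mathcal Co$ for $o\in SU(n)$. It is also invariant under multiplication by $e^{2\pi i/n}$: replace $u$ by $e^{\pi i/n}uo$, with $o$ real orthogonal of determinant $-1$. Consequently $e^{2\pi i\phi/n}\mathcal C$ has the COE law when $\phi$ is independent and uniform in $[0,1]$.

{\em Step 2: closing the other channels.} Write $B$ in blocks for $\CC^n\oplus\CC^{N-n}$. If $1+B_{22}(t)$ is singular then $t$ is a crossing of $B$, so there are only finitely many such times. At all other times put
\[ Jx=(x,z),\qquad z=-(1+B_{22})^{-1}B_{21}x,\qquad \Theta=B_{11}-B_{12}(1+B_{22})^{-1}B_{21}. \]
Then $BJx=(\Theta x,-z)$. So $\Theta$ is symmetric and unitary. Being meromorphic and bounded, it is analytic on all of $[0,\tau]$. Differentiating $BJx=(\Theta x,-z)$ and pairing with $BJx$ gives $Q_\Theta=J^*Q_BJ$. In particular \eqref{eq:cross} applies to $\mathcal C\Theta$.

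Away from the singular times, $\mathcal C\Theta$ and $(\mathcal C\oplus1)B$ have the same crossings. Almost surely no singular time is a crossing of $\mathcal C\Theta$. Applying \eqref{eq:cross} to both families gives
\[ \frac1{2\pi}\int_0^\tau\tr Q_\Theta\le(1+3\delta)\tau . \]
The space $\{(x,0):B_{21}x=0\}$ has codimension at most $4M$ in $\CC^N$, and on it the forms $Q_\Theta$ and $Q_B$ agree. Hence $\tr\min(Q_\Theta,\delta)\ge2\pi(1-\delta)$ outside a set of measure $\delta\tau$. Comparing the two bounds, we find $\int\tr(Q_\Theta-\delta)_+=O(\delta\tau)$. Since $\|Q\|_{\rm HS}\le(\delta\tr Q)^{1/2}+\tr(Q-\delta)_+$ for $Q\ge0$, we obtain
\begin{equation}\label{eq:hs}
\int_0^\tau\Bigl(\Bigl|\frac{\tr Q_\Theta}{2\pi}-1\Bigr|+\|Q_\Theta\|_{\rm HS}\Bigr)dt=O(\delta^{1/2}\tau).
\end{equation}
The same comparison shows that $(\mathcal C\oplus1)B$ has at most $O(\delta\tau)$ crossings beyond those of $\mathcal C\Theta$. They change the frequency by $O(\delta)$.

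{\em Step 3: the eigenphases move almost rigidly.} Let $-e^{2\pi i\theta_j(t)}$ be the eigenvalues of $\mathcal C\Theta(t)$. At a fixed time write $\Theta=oo^{\mathsf T}$ with $o$ unitary. Then $\mathcal C\Theta$ is similar to $o^{\mathsf T}\mathcal Co$, which has the law of $\mathcal C$ times a constant. This symmetric unitary matrix almost surely has simple spectrum, with real orthonormal eigenvectors $e_j$. Its law is invariant under conjugation by $SO(n)$, so a randomly chosen $\pm e_j$ is uniform on the real unit sphere.

First order perturbation theory gives $2\pi\theta_j'=\langle Ye_j,e_j\rangle$. Here $Y=-io^{-1}\Theta'(o^{\mathsf T})^{-1}$ is real symmetric and unitarily equivalent to $Q_\Theta$. On the unit sphere, $\langle Ye,e\rangle$ has mean $\tr Y/n$ and variance at most $2\|Y\|_{\rm HS}^2/n^2$. Therefore
\begin{equation}\label{eq:vel}
\EE\,\frac1n\sum_j|n\theta_j'-1|\le\Bigl|\frac{\tr Q_\Theta}{2\pi}-1\Bigr|+\|Q_\Theta\|_{\rm HS}.
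\end{equation}

Divide $[0,\tau]$ into windows $I=[t_0,t_0+K]$, where $K$ is a large integer, and a shorter remainder. On $I$ we compare $\mathcal C\Theta(t)$ with the rigid rotation $e^{2\pi i(t-t_0)/n}\mathcal C\Theta(t_0)$. Put $d_j=\int_I|n\theta_j'-1|$. The numbers of crossings of the two families in $(t_0,t]$ differ by at most
\[ \sum_j\Bigl(\Bigl\lfloor\theta_j(t_0)+\frac{t-t_0+d_j}n\Bigr\rfloor-\Bigl\lfloor\theta_j(t_0)+\frac{t-t_0-d_j}n\Bigr\rfloor\Bigr). \]
Multiplying $\mathcal C$ by an $n$th root of unity does not change the $d_j$. If we average over these roots and integrate over $t\in I$, the sum becomes $(2K/n)\sum_jd_j$. By \eqref{eq:hs} and \eqref{eq:vel}, the set of $t$ at which the two counts differ has expected measure $O(K\delta^{1/2}\tau)$, summed over all windows.

By Step 1, the crossings of the rigid rotation become the scaled eigenphases of the COE after a random translation by at most $1$. So the frequency of the pattern among them in $I$ is close to $P$ in $L^1$, provided that $K$ is large and $n$ is large in terms of $K$. The ends of the windows and the remainder contribute $O(1/K+K/\tau)$. Choosing first $K$ and then $\delta$, we get $\EE|\fr-P|\le\eta^2$. Markov's inequality completes the proof.
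\end{proof}

\section{Products of random unitary matrices}

We do not show that $G(E)$ is close to Haar measure on $U(N)$. By \eqref{eq:X}, the channels with $k$ near $N$ are coupled too weakly for that. Instead we show that a Haar factor on the other channels may be inserted in upper bounds. The argument is a quantitative relative of the Kawada--It\^o theorem and of the entropy method for random walks \cite{KV}. To obtain almost sure statements we treat several energies at once.

Let $\mathbf G=\prod_{i\le m}U(N_i)$, regarded as a group of block diagonal matrices of size at most $\lambda^2$. In each block choose an interval of indices. Let $\mathbf H\subset\mathbf G$ be the product of the special unitary groups on these intervals. A {\em link} is a pair $(k,k+1)$ contained in one of the intervals.

Let $D=\diag(e^{i\kappa_k})$, and let $X$ be block diagonal and skew-Hermitian with $\|X\|\le1$. Put $X_j=D^{-j}XD^j$. We call $(D,X)$ {\em $A$-nonresonant} if
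\begin{equation}\label{eq:nr}
|X_{k,k+1}|\ge\lambda^{-A},\qquad \dist(\kappa_{k+1}-\kappa_k-\kappa_{l'}+\kappa_{k'},2\pi\ZZ)\ge\lambda^{-A}
\end{equation}
for every link and every other ordered pair $(k',l')$ of indices from a common block. The case $k'=l'$ is included.

\begin{prop}\label{p:mix}
Fix $A\ge1$ and put $q=\lceil\lambda^{3A+20}\rceil$, $s=q^{-4}$, $\ell=4q^{25}$. Let $(D,X)$ be $A$-nonresonant. Let $\gamma_1,\dots,\gamma_\ell\in\mathbf G$ be independent, with
\begin{equation}\label{eq:supp}
\PP\bigl(\|\gamma_j-e^{s'X_j}\|\le\lambda s^2\bigr)\ge s^2/\lambda\qquad\text{for }s'=0\text{ and }s'=s .
\end{equation}
If $F:\mathbf G\to[0,1]$ is $\lambda^A$-Lipschitz in the operator norm and $\lambda$ is large, then
\[ \EE F(\gamma_\ell\cdots\gamma_1)\le\sup_{g,g'\in\mathbf G}\int_{\mathbf H}F(ghg')\,dh+\frac3\lambda . \]
\end{prop}

\begin{proof}
Put $\Phi_j(g)=\EE F(g\gamma_j\cdots\gamma_1)$ and $f_j=e^{\beta\Phi_j}$, where $\beta=\lambda^7$. We have $\Phi_j(g)=\EE\Phi_{j-1}(g\gamma_j)$. So the quantity to be estimated, $\Phi_\ell(1)$, is at most $\max\Phi_j$ for every $j$. By Jensen's inequality, $f_j\le\EE f_{j-1}(\cdot\,\gamma_j)$. Expanding the square in $L^2(\mathbf G)$, with Haar probability measure, we get
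\begin{equation}\label{eq:energy}
\EE\|f_{j-1}(\cdot\,\gamma_j)-f_j\|^2\le\|f_{j-1}\|^2-\|f_j\|^2 .
\end{equation}
The numbers $\log\|f_j\|^2$ decrease and lie in $[0,2\beta]$. So over some stretch $j_0<j\le j_0+q$ they drop by at most $4\beta q/\ell=\beta s^6$. Divide all the $f_j$ by $\|f_{j_0}\|$, and write $f=f_{j_0}$, $\Phi=\Phi_{j_0}$. On this stretch the right side of \eqref{eq:energy} is then at most $\beta s^6$.

We show that $f$ is nearly invariant under $\mathbf H$. Put $d(g)=\|f(\cdot\,g)-f\|$. Then $d(gg')\le d(g)+d(g')$ and $d(g^{-1})=d(g)$. For $j\ge j_0$ we also have
\begin{equation}\label{eq:lip}
\|f_j(\cdot\,g)-f_j(\cdot\,g')\|\le\lambda^{A+7}\|g-g'\| .
\end{equation}
Let $b=\lambda^{A+8}$. By \eqref{eq:supp}, \eqref{eq:energy} and \eqref{eq:lip}, on the stretch we have
\[ \|f_{j-1}(\cdot\,e^{s'X_j})-f_j\|\le2bs^2,\qquad s'=0,s . \]
The case $s'=0$ gives $\|f_j-f\|\le2qbs^2$. The case $s'=s$ then gives
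\begin{equation}\label{eq:gen}
d(e^{sX_j})\le6qbs^2,\qquad j_0<j\le j_0+q .
\end{equation}

Fix a link and a complex number $z$ with $|z|\le\pi$. Let $Y_z$ be the matrix whose only nonzero entries are $z$ at $(k,k+1)$ and $-\bar z$ at $(k+1,k)$. Put
\[ Y=\sum_{j_0<j\le j_0+q}c_jX_j,\qquad c_j=\frac2q\re\frac{z\,e^{-ij(\kappa_{k+1}-\kappa_k)}}{X_{k,k+1}} . \]
Then $\sum|c_j|\le2\pi\lambda^A$. Summing geometric series entry by entry and using \eqref{eq:nr}, we find $\|Y-Y_z\|=O(\lambda^{2A+1}/q)$.

Let $m_j=\lfloor c_jq^2\rfloor$. Since $s=q^{-4}$, Taylor expansion gives
\[ \prod_je^{m_jsX_j}=e^{Y/q^2}+O(q^{-3}). \]
The $q^2$th power of the left side is a word of length $O(\lambda^Aq^4)$ in the $e^{\pm sX_j}$, and it equals $e^Y+O(1/q)$. By \eqref{eq:lip} and \eqref{eq:gen},
\[ d(e^{Y_z})=O(\lambda^Abq^{-3}+\lambda^{2A+1}b/q)=O(\lambda^{-11}). \]
By Euler's angles, every element of the group $SU(2)$ on a link is a product of three matrices $e^{Y_z}$. By Givens elimination, every element of $\mathbf H$ is a product of at most $\lambda^4$ elements of these groups. Thus $d(h)=O(\lambda^{-7})$ for all $h\in\mathbf H$. Since $\Phi$ is an average of right translates of $F$, it follows that
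\[ \int_{\mathbf G}\Phi f^2=\int_{\mathbf H}\int_{\mathbf G}\Phi(gh)f(gh)^2\,dg\,dh\le\sup_{g,g'}\int_{\mathbf H}F(ghg')\,dh+O(\lambda^{-7}). \]

It remains to compare the left side with $\max\Phi$. A covering argument shows that a ball of radius $\lambda^{-A-1}$ in $\mathbf G$ has measure at least $e^{-\lambda^5}$. On the ball centred at a maximum point, $\Phi\ge\max\Phi-1/\lambda$. So the probability measure $f^2dg$ gives mass at most $e^{\lambda^5-2\beta/\lambda}\le e^{-\lambda}$ to the set $\{\Phi<\max\Phi-2/\lambda\}$. Hence $\max\Phi\le\int\Phi f^2+2/\lambda+e^{-\lambda}$.
\end{proof}

We apply this to regular energies $E^{(1)},\dots,E^{(m)}$, with $m=\lceil(\log T)^{1/2}\rceil$. In the $i$th block we take $D$ and $X$ from Lemma \ref{l:born} at the energy $E^{(i)}$. The interval of indices is $\epsilon\lambda\le k\le N_i-\epsilon\lambda$.

\begin{lem}\label{l:nr}
There is an absolute constant $A\ge24$ such that, for fixed $\epsilon>0$ and large $T$, the $m$-tuples of regular energies that are not $A$-nonresonant have measure at most $T^m/\lambda$.
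\end{lem}

\begin{proof}
Fix a link in the $i$th block, and fix all the energies except $E=E^{(i)}$. On each interval of regular energies, the combination of $\kappa$'s in \eqref{eq:nr} has the form
\[ \psi(E)=c_0+\sum_jc_j\bigl(E-W(r_1)-k_j^2\bigr)^{1/2}. \]
There are between one and four terms, the $k_j$ are distinct, and the $c_j$ are nonzero integers with $|c_j|\le2$. The numbers $y_j=(E-W(r_1)-k_j^2)^{-1}$ lie in $[1/2T,1]$ and are separated by at least $1/4T^2$. The derivative $\psi^{(p)}$ is a nonzero constant times $\sum c_jy_j^{p-1/2}$. By Vandermonde's determinant, $\max_{1\le p\le4}|\psi^{(p)}|\ge\lambda^{-C}$ with $C$ absolute. The derivatives of orders $1$ to $5$ are bounded.

We can therefore divide the regular energies into $\lambda^{O(1)}$ intervals of length at most one, on each of which one of the first four derivatives stays above $\lambda^{-C}/2$ in absolute value. Van der Corput's sublevel set estimate gives
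\begin{equation}\label{eq:sub}
|\{E:\dist(\psi(E),2\pi\ZZ)<\zeta\}|\le\lambda^{C'}\zeta^{1/4},
\end{equation}
with $C'$ absolute. There are $O(\lambda^4)$ choices of a link and another pair. This deals with the second condition in \eqref{eq:nr}.

For the first condition, note that $\pi\varphi_k\varphi_{k+1}=\cos y-\cos(2k+1)y$ and $k\ge\epsilon\lambda$. By \eqref{eq:X},
\[ |X_{k,k+1}|\ge(10\lambda)^{-1}|\hat v(\nu)|-O(\lambda^{-\infty}),\qquad \nu=\kappa_{k+1}-\kappa_k=O(\epsilon^{-1/2}). \]
By \eqref{eq:v}, the function $\hat v$ has finitely many zeros $\nu_0$ in this range, all of them simple. We apply \eqref{eq:sub} to $\psi=\nu-\nu_0$ for each of them.
\end{proof}

We fix this value of $A$, which determines $q$, $s$ and $\ell$. We choose the constant $c$ of Sect.~2 so large that $\ell\le r_1^{1/8}$. Then also $r_1^{-1/4}\le s^2$. This fixes $\alpha_0$.

By Lemma \ref{l:born}, the matrices $\gamma_{r_1+1},\dots,\gamma_{r_1+\ell}$ of \eqref{eq:G}, taken at the $m$ energies simultaneously, satisfy \eqref{eq:supp} with $X$ replaced by $D^{-r_1}XD^{r_1}$. Indeed, the event $\xi_j\in[s',s'+s^2]$ has probability at least a constant times $s^2$.

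\begin{proof}[Proof of the Theorem]
We treat the open and closed cases together. Fix a pattern and $0<\eta<1/2$. Take $\delta$ from Proposition \ref{p:univ}, and then $\epsilon<1/20$ from Proposition \ref{p:det}(ii). Put $M=3\epsilon\lambda$, and let $\mathcal H$ be spanned by the modes $\epsilon\lambda\le k\le N-\epsilon\lambda$.

Let $\mathcal A$ be the set of regular $E$ for which $S_E^0$ satisfies the hypotheses of Proposition \ref{p:univ}. By Proposition \ref{p:det} it has measure $(1-o(1))T$. For $E\in\mathcal A$ and $g\in U(N)$ put
\[ F_E(g)=\PP_\gamma\bigl(|\fr((g\gamma)^{\mathsf T}S_E^0\,g\gamma)-P|>\eta\bigr). \]
Here $\gamma$ is uniform in the ball of radius $\lambda^{-20}$ about $1\in U(N)$, for the Riemannian metric given by the Hilbert--Schmidt norm.

The group $U(N)$ has nonnegative Ricci curvature. By the Bishop--Gromov inequality, shrinking the radius of this ball by $\zeta$ removes at most a fraction $N^2\lambda^{20}\zeta$ of its volume. So $F_E$ is $\lambda^{23}$-Lipschitz in the operator norm. By Proposition \ref{p:univ},
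\[ \int_{SU(\mathcal H)}F_E(ghg')\,dh\le\eta\qquad\text{for all }g,g'\in U(N). \]

Both $\mathcal A$ and $F_E$ depend only on the $\xi_j$ with $j\ge R$. Let
\[ Y_T=\frac1T\int_{\mathcal A}F_E(G(E))\,dE . \]
We condition on all the $\xi_j$ except those with $r_1<j\le r_1+\ell$, and write $Y_T^m$ as an integral over $\mathcal A^m$. For each nonresonant $m$-tuple we apply Proposition \ref{p:mix} to the product of the $m$ functions $F_{E^{(i)}}$, translated on both sides by the fixed factors in \eqref{eq:G}. Together with Lemma \ref{l:nr}, this gives $\EE Y_T^m\le\eta^m+4/\lambda$. Hence
\[ \PP(Y_T>2\eta)\le2^{-m}+4(2\eta)^{-m}\lambda^{-1}. \]
This is summable over $T=2^i$. So almost surely $Y_T\le2\eta$ for all large dyadic $T$.

By Proposition \ref{p:det}(i), (iii) and (iv), for $E$ outside a set of measure $o(T)$, Lemma \ref{l:stab} applies to $U=S_E$ and $\tilde U=(G\gamma)^{\mathsf T}S_E^0G\gamma$, for every $\gamma$ in the ball. For such $E\in\mathcal A$, the inequality $|\fr(S_E)-P|>(C_0+1)\eta$ forces $F_E(G(E))=1$. It therefore holds on a set of measure at most $(2\eta+o(1))T$. Letting $\eta\to0$ along a sequence, we conclude that almost surely
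\begin{equation}\label{eq:final}
\frac1T\int_{E\in[T,2T]\text{ regular}}|\fr(S_E)-P|\,dE\longrightarrow0,\qquad T=2^i\to\infty .
\end{equation}
This holds simultaneously for the countably many patterns with rational $s_i$. Convergence for these patterns implies convergence in law to $\mathrm{Sine}_1$, and hence convergence for all patterns. So it suffices to consider them.

In the open case, the crossings of $S_E$ form a reflected and translated copy of $\mathcal X_E$, which has period $N=o(\tau)$. Part (b) follows from \eqref{eq:final} by a diagonal argument.

In the closed case, $x(E+t/\rho(E))=x(E)+t+o(1)$ uniformly for $0\le t\le\tau$. By the last assertion of Proposition \ref{p:det}, the frequency of the pattern in $\mathcal X$ over $[x(E),x(E)+\tau]$ differs from $\fr(S_E)$ by a quantity whose mean absolute value is $o(1)$. The density $\rho$ varies by a bounded factor on $[T,2T]$. So the frequency over $[x,x+\tau]$ tends to $P$ in the mean over $x\in[x(T),x(2T)]$. Fubini's theorem and summation over dyadic $T$ give part (a).

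Finally, consider the pattern $p=1$, $s_1=s$, $k_1=0$, and denote its probability by $P(s)$. By (a) and \eqref{eq:weyl},
\[ \frac1J\sum_{j\le J}(x_{j+1}-x_j-s)_+\longrightarrow P(s). \]
These functions of $s$ are convex and $P$ is differentiable, so their derivatives converge too. Thus the proportion of spacings exceeding $s$ tends to $-P'(s)$, which is the Gaudin--Mehta law. The same argument applies to the phase shifts.
\end{proof}

\end{document}
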